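# Deterministic backward stable algorithms for matrix, pencil and polynomial eigenvalue problems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic floating-point algorithm that computes a generalized Schur form of every $N\times N$ pencil in $O(N^3\log^2(1/u))$ operations, with backward error $O(N^3\log^3(1/u)\,u)$, where $u$ is the unit roundoff. Earlier provable algorithms of comparable cost, even for a single matrix, use either exact arithmetic, or randomness together with a multiple of the target precision.

We then solve the polynomial eigenvalue problem for arbitrary degree and arbitrary coefficient norms. The computed eigenvalues are exactly those of one nearby matrix polynomial, and the change in each coefficient is small relative to the Newton polygon. Normwise stability for a single linearization cannot imply such a bound. We replace the linearization by a product of logarithmically many factors.

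## 1. Introduction

Bueno, Dopico, Pérez, Saavedra and Zykoski [7] list global backward stability among the requirements on a linearization of $P(\lambda)=\sum_{i=0}^d P_i\lambda^i$, and they unified the Fiedler-like pencils with such an analysis in view. The goal is an algorithm whose output is the exact spectrum of a polynomial close to $P$. Two things have been missing.

**A pencil solver that is both convergent and backward stable.** The QR and QZ algorithms [16] are backward stable when they converge, but their usual shift strategies have no general convergence guarantee. The best provable results for backward error $\varepsilon$ are these.

- Following Armentano et al. [2], Banks, Garza-Vargas, Kulkarni and Srivastava [3] gave a randomized algorithm in nearly matrix multiplication time, using $O(\log^4(N/\varepsilon)\log N)$ bits. Banks, Garza-Vargas and Srivastava [4] gave a randomized shifted QR algorithm with polylogarithmic precision. Demmel, Dumitriu and Schneider [10] extended the approach of [3] to pencils, with an exact-arithmetic analysis.
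- Colbrook [8] solved Problem 3.3 of [1] with a randomized Schur algorithm that uses $O(N^3\log^2(N/\varepsilon))$ operations and $C\log(N/\varepsilon)$ bits. The guaranteed backward error is therefore a fractional power of $u$.
- Colbrook [9] gave a deterministic nearly cubic algorithm in exact arithmetic, where operations on arbitrarily long numbers have unit cost.
- For Hermitian matrices, Shah [18] gave a randomized algorithm with $\log_2(1/\varepsilon)+O(\log N+\log\log(1/\varepsilon))$ bits.

**A way to handle coefficients of very different sizes.** The analyses of Van Dooren and Dewilde [21] and of Dopico, Lawrence, Pérez and Van Dooren [11] bound every $\Delta P_i$ relative to the largest coefficient. Tropical scaling [12] helps, and Zeng and Su [22] control individual eigenpairs of quadratics. Tisseur and Van Barel [20] introduced the Newton polygon backward error used below. They proved stability of a root finder under an unproved assumption that the errors of QZ are graded. Pérez [17] treats individual eigenpairs in any degree with up to $2(d-1)$ pencils. He notes that this does not yet give a stable eigensolver, because eigenvalues may be missed or counted twice.

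### Model

We use the standard model [13]. Each arithmetic operation and square root has an arbitrary relative error of at most $u$. Comparisons, reading an exponent and scaling by powers of two are exact. There is no overflow or underflow. No extended precision is used or simulated.

Put $\ell=\lceil\log_2(1/u)\rceil$. The letter $C$ and the notation $O(\cdot)$ stand for absolute constants. "Small" means below a suitable absolute constant. Unmarked norms are Euclidean or spectral. We use the standard error bounds for inner products, triangular solves and Givens rotations [13, Chapters 3, 8, 19].

### Results

**Theorem 1.** *There is a deterministic algorithm with the following property. Let $A,B\in\mathbb C^{N\times N}$ be arbitrary, and suppose $\varepsilon:=CN^3\ell^3u\le1$. The algorithm stops after $O(N^3\ell^2)$ operations. It returns upper triangular $R_A,R_B$, and matrices within $\varepsilon$ of unitary matrices $Q,Z$, such that*
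$$\|A-QR_AZ^*\|_F\le\varepsilon\|A\|_F,\qquad \|B-QR_BZ^*\|_F\le\varepsilon\|B\|_F .$$

Thus $\log_2(1/\varepsilon)+O(\log N+\log\log(1/\varepsilon))$ bits suffice. The leading term is what is needed merely to store the answer.

Take $B=I$, with $\sqrt N\varepsilon$ small. Then $Q^*AQ$ is within $O(\sqrt N\varepsilon)\|A\|$ of the triangular matrix $R_AR_B^{-1}$, so we also obtain the ordinary Schur form. Compared with [8], the operation count is the same, the randomness is removed, and the error is linear in $u$ up to logarithms.

Now let $P$ be $n\times n$ with $P_0,P_d\ne0$, and put $N=nd$. Let $w_0,\dots,w_d$ be the least log-concave sequence with $w_i\ge\|P_i\|_F$. This is the Newton polygon of $P$. The tropical roots $\tau_i=w_{i-1}/w_i$ are nondecreasing. Put
$$\kappa=\tau_d/\tau_1,\qquad \Lambda=\log_2(2\kappa/u).$$

**Theorem 2.** *There is a deterministic algorithm with the following property. Let $P$ be as above, regular or singular, and suppose $\varepsilon:=(N\Lambda)^Cu\le1$. The algorithm stops after $O(N^4\Lambda+N^3\Lambda^4)$ operations. It returns $N$ pairs $(\alpha_j,\beta_j)$ such that, for a single perturbation $\Delta P$ and some $c\neq0$,*
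$$\det(P+\Delta P)(\lambda)=c\prod_{j=1}^N(\alpha_j-\lambda\beta_j),\qquad \|\Delta P_i\|_F\le\varepsilon w_i\quad(0\le i\le d).\tag{1}$$

The weights $w_i$ cannot be replaced by $\|P_i\|_F$, even for scalar quadratics [14]. However, $\max_i w_ir^i=\max_i\|P_i\|_Fr^i$ for all $r\geq0$. Hence every finite computed eigenvalue satisfies
$$\sigma_{\min}(P(\lambda))\le(d+1)\varepsilon\max_i\|P_i\|_F|\lambda|^i .$$
So each one also has a small coefficientwise backward error in the sense of Tisseur [19], and by (1) none is missed or duplicated.

Theorem 2 rests on an explicit reduction to a product eigenvalue problem with $O(\log 2\kappa)$ factors (Theorem 4.2). The existing periodic QZ algorithm [5] can also be applied to that product. When it converges at its usual rate, it achieves (1) in $O(N^3\log2\kappa)$ operations. Proposition 4.3 shows that the number of factors is nearly optimal.

Our unconditional cost in Theorem 2 is quartic. We do not compute minimal indices, preserve symmetry structures, or analyze the classical shift strategies. Constants are not optimized.

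## 2. Finding one approximate eigenvector

The spectrum of a matrix is nonempty because otherwise its resolvent would contradict Liouville's theorem. We turn this proof into an algorithm. Inverse iteration gives local power series for approximate solutions of $(A-\lambda B)y=b$. If one series diverges quickly, we zoom in on its disc. If none does, two of them must disagree somewhere, and their difference is an approximate eigenvector. Zooming over a net of shifts also appears in [4, Part III], where it requires a well-conditioned eigenbasis. No such condition is needed here.

Let $M(\lambda)=A-\lambda B$ with $\|A\|,\|B\|=O(1)$. Put $k=2\ell$, and let $\eta\ge N\ell u$ with $k\eta$ small. We access the pencil through two *basic operations*:

- **Multiply:** given $v$, return $b$ with $\|b-Bv\|\le\eta\|v\|$.
- **Solve:** given $b$ and $|s|\le20$, return $v$ with $\|M(s)v-b\|\le\eta\|v\|$.

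We assume the same operations for the *reversed* pencil $B-\lambda A$. The errors in different calls may be unrelated.

### Patches

A *patch* with center $c$ and radius $r$ is a vector polynomial $y$ of degree at most $k+1$ in a local variable $\zeta$. There are two kinds.

- For an *inner* patch, $\zeta=(\lambda-c)/r$.
- For an *outer* patch, $\zeta=r/(\lambda-c)$ and $y$ has no constant term.

The *region* $U$, the *core* and the *enlarged region* $U^+$ of a patch are the sets of $\lambda$ where $|\zeta|\le1$, $|\zeta|\le\frac12$ and $|\zeta|\le1+1/k$, respectively. Write $|y|=\max_{|\zeta|\le1}\|y\|$.

By Cauchy's estimate, every coefficient of $y$ has norm at most $|y|$. The maximum principle for the reversed polynomial gives $\|y\|\le C|y|$ for $|\zeta|\le1+2/k$. Therefore
$$\|dy/d\zeta\|\le Ck|y|\quad\text{on }U^+ .\tag{2}$$

A patch *solves* $My=b$ if $\|M(\lambda)y-b\|\le C_0k\eta|y|$ on $U^+$. Here $C_0$ is a fixed, sufficiently large constant.

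The *chain* with data $(b,s,\rho)$, where $\rho\le2$ is a power of two, is
$$v_0=\mathrm{Solve}(b,s),\qquad v_j=\mathrm{Solve}\big(\rho\,\mathrm{Multiply}(v_{j-1}),s\big)\quad(1\le j\le k).$$
Put $b'=\rho\,\mathrm{Multiply}(v_k)$. Call the chain *slow* if $\|v_k\|\le\|v_0\|/u$, and *fast* otherwise. An error of a factor two in this test is harmless.

**Lemma 2.1.** *A slow chain gives an inner patch with center $s$ and radius $\rho/2$ that solves $My=b$. A fast chain gives a nonzero outer patch with center $s$ and radius $\rho$ that solves $My=b'$.*

*Proof.* Put $\lambda=s+\rho t$ and $v_{-1}=v_{k+1}=0$. Comparing coefficients gives
$$M(\lambda)\sum_{j=0}^kt^jv_j=b-t^{k+1}b'+\sum_{j=0}^{k+1}t^jf_j,\qquad \|f_j\|\le2\eta(\|v_j\|+\|v_{j-1}\|).\tag{3}$$

If the chain is slow, take $t=\zeta/2$ and $y=\sum_j2^{-j}v_j\zeta^j$. On $U^+$ the last sum in (3) is $O(k\eta|y|)$. Also
$$\|t^{k+1}b'\|\le C2^{-k}\|v_k\|\le Cu\|v_0\|\le Cu|y| .$$

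If the chain is fast, take $t=1/\zeta$ and $y=-\sum_jv_j\zeta^{k+1-j}$. Multiplying (3) by $-\zeta^{k+1}$ gives $My=b'-\zeta^{k+1}b+O(k\eta|y|)$ on $U^+$. Finally, $\|b\|\le C\|v_0\|\le Cu\|v_k\|\le Cu|y|$. ∎

The next lemma is the quantitative Liouville theorem. It does not involve the pencil.

**Lemma 2.2.** *Consider $p$ patches $y_i$, exactly one of them outer, whose cores cover $\mathbb C$. Suppose each region meets $O(1)$ others, and regions that meet have radii within a constant factor. Let $Y=\max_i|y_i|>0$. Suppose that $pk\eta$ is small and the coefficients are available with relative error $\eta$.*

*Then in $O(p^2k^2N)$ operations we can find two regions $U_i,U_j$ that meet, a point $\lambda\in U_i^+\cap U_j^+$, and a vector $x$ with*
$$\|x-(y_i-y_j)(\lambda)\|\le Ck\eta Y,\qquad \|x\|\ge Y/(Cp).$$

*Proof.* Let $J$ be the maximum of $\|y_i-y_j\|$ on $U_i\cap U_j$, over all pairs. We first show that $Y\le CpJ$.

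For each patch, take a smooth bump function of $\zeta$ that equals one on the core and is supported inside the region. Dividing by their sum gives a partition of unity $\chi_i$, with $|\bar\partial\chi_i|\le C/r_i$ for the inner patches. The integral of $1/|z-\lambda|$ over a disc of radius $r$ is at most $2\pi r$. Using $\sum_i\bar\partial\chi_i=0$ to handle the outer patch, we get
$$\int\sum_i\frac{|\bar\partial\chi_i(z)|}{|z-\lambda|}\,dA(z)\le Cp\quad\text{for all }\lambda .$$

The function $f=\sum_i\chi_iy_i$ is smooth, is holomorphic near infinity, and vanishes there. On $U_j$,
$$\|f-y_j\|\le J,\qquad \bar\partial f=\sum_i(\bar\partial\chi_i)(y_i-y_j).$$
The Cauchy–Pompeiu formula $f(\lambda)=\frac1\pi\int\bar\partial f(z)\,(\lambda-z)^{-1}dA(z)$ gives $\|f\|\le CpJ$. Hence $Y\le CpJ$.

By the maximum principle, $J$ is attained on the boundary circle of one of the two regions involved. Place test points along each circle with spacing $r_i/(C_1pk)$, where $C_1$ is large. For each pair of regions that meet, evaluate $y_i-y_j$ at those test points of their circles where both local variables have modulus at most $1+1/(2k)$. By (2), one of these values has norm at least $J/2$. Horner's rule computes each value with error $O(k\eta Y)$, which is at most $J/8$. Return the largest computed value. There are $O(p^2k)$ evaluations, each costing $O(kN)$. ∎

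**Proposition 2.3.** *Each of the following takes $O(\ell^2)$ basic operations and $O(\ell^2N)$ other operations.*

*(a) Given a nonzero outer patch solving $My=b$, with center $|c|\le4$ and radius $r\le2$ a power of two, find $x\ne0$ and $\lambda$ with*
$$\|M(\lambda)x\|\le C\ell\eta\|x\|,\qquad|\lambda-c|\le6r .$$

*(b) Given only a vector $b\neq0$, find $x\neq0$ and $|\lambda|\le12$ with the same residual bound, either for $M$ or for its reversal.*

*Proof.* (a) A *round* runs the chains $(b,s,r/2)$ for the $O(1)$ points
$$s\in c+\tfrac r8(\mathbb Z+i\mathbb Z),\qquad |s-c|\le3r .$$

Suppose all of them are slow. Their cores have radius $r/8$ and cover $|\lambda-c|\le2r$, and the core of the outer patch covers the rest. Lemma 2.2 applies with $p=O(1)$. All these patches solve $My=b$ with the same $b$, so
$$\|M(\lambda)x\|\le Ck\eta Y\le Ck\eta\|x\| ,$$
and we stop.

Otherwise take the first fast chain. Replace the outer patch by the one it provides, replace $(b,c,r)$ by $(b',s,r/2)$, and start a new round. The constant $C_0$ does not grow, since Lemma 2.1 does not use the previous patch.

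We also stop if a fast chain has $\rho\le u$. In that case choose $j\ge1$ with $\|v_j\|$ largest. Since $\|v_0\|\le\|v_k\|$, we have $\|M(s)v_j\|\le C(\rho+\eta)\|v_j\|$, as required.

There are $O(\ell)$ rounds, each with $O(\ell)$ basic operations. A round of radius $r'$ moves the center by at most $3r'$, or stops within $4r'$ of it. This gives the bound $6r$. The centers are sums of $O(\ell)$ dyadic numbers and are stored with error $O(\ell u)$, which changes $\eta$ only by a constant factor. The evaluations in Lemma 2.2 use only coordinates relative to the current center and radius.

(b) Run the chain $(b,0,1)$. If it is fast, apply (a). If it is slow, it gives a nonzero inner patch $y$ of degree at most $k$ on $|\lambda|\le\frac12$. With $\mu=1/\lambda$,
$$(B-\mu A)(-\lambda y)=(A-\lambda B)y .\tag{4}$$
So $-\lambda y$ is a nonzero outer patch for the reversed pencil, with center $0$ and radius $2$. Apply (a) to it. ∎

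## 3. Proof of Theorem 1

Deflating an arbitrary approximate eigenvector destroys Hessenberg form, and restoring that form costs $O(N^3)$. We avoid this by performing each Solve as a QZ step. The whole search then takes place in the first $O(\ell^2)$ coordinates, where deflation is cheap. This is a form of aggressive early deflation [6]. Building the step from a vector follows the idea of perfect shifts [15].

If $A=0$ or $B=0$, a QR factorization suffices. Otherwise scale by powers of two so that both Frobenius norms lie in $[\frac14,1]$. Use rotations to make $A$ upper Hessenberg and $B$ upper triangular [16]. This costs $O(N^3)$ and has error $O(N^2u)$.

We describe one deflation. Write $\mathcal E_p$ for the span of the first $\min(p,N)$ coordinate vectors.

### One QZ step

Replace any zero among $a_{i,i-1}$ and $b_{NN}$ by $u$. Given a shift $\sigma$, run Hyman's recurrence. Set $z_N=1$, and for $i=N,\dots,1$ compute
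$$y_i=\sum_{j\ge i}b_{ij}z_j,\qquad z_{i-1}=\Big(\sigma y_i-\sum_{j\ge i}a_{ij}z_j\Big)\Big/a_{i,i-1}\quad(\text{if }i\ge2).$$
As for a triangular solve, the rounding errors in row $i$ can be assigned to the entries of that row. So the computed vectors satisfy exactly
$$\tilde Bz=y,\qquad \tilde Az-\sigma y\in\mathcal E_1,\tag{5}$$
where $|\tilde A-A|\le CNu|A|$ and $|\tilde B-B|\le CNu|B|$ entrywise. In particular $\tilde A$ is Hessenberg, $\tilde B$ is triangular, and $y_N\ne0$.

Let $Z^*$ be the exact product of the rotations in the planes $(N-1,N),\dots,(1,2)$, applied in that order, that maps $z$ into $\mathcal E_1$. Define $Q^*$ from $y$ in the same way. Both map $\mathcal E_p$ into $\mathcal E_{p+1}$. Since $z_N,y_N\neq0$, counting dimensions gives
$$Z\mathcal E_p=\mathbb Cz+\mathcal E_{p-1},\qquad Q\mathcal E_p=\mathbb Cy+\mathcal E_{p-1}.$$
Together with (5), this yields
$$\tilde BZ\mathcal E_p\subseteq Q\mathcal E_p,\qquad \tilde AZ\mathcal E_p\subseteq Q\mathcal E_{p+1},\qquad(\tilde A-\sigma\tilde B)Z\mathcal E_p\subseteq\mathcal E_p .\tag{6}$$
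Thus $Q^*(\tilde A,\tilde B)Z$ is again Hessenberg–triangular, and $(\tilde A-\sigma\tilde B)Z$ is upper triangular.

The entries of the rotations are quotients of entries and tail norms of the stored vectors $z,y$. They are therefore computed with error $O(Nu)$. Apply the rotations, and set to zero the entries that vanish by (6). This gives the new pair in $O(N^2)$ operations, with Frobenius error $O(N^2u)$.

### The basic operations

To solve $(A-sB)v=b$ with $b\in\mathcal E_p$, perform the step with $\sigma=s$. Let $R$ be the upper triangle of the computed matrix $(A-sB)Z$, with any zero diagonal entry replaced by $u$. Back substitution in $Rx=b$ gives $x\in\mathcal E_p$ with
$$\|(A-sB)Zx-b\|\le CN^2u\|x\| .$$
So $x$ is the required solution, expressed in the new coordinates.

For $B-sA$, first replace $s$ by $u$ if $|s|<u$, and use $\sigma=1/s$. Then $B-sA$ is within $O(Nu)$ of $-\sigma^{-1}(\tilde A-\sigma\tilde B)$, and the same argument applies. Multiply is an ordinary matrix–vector product, which maps $\mathcal E_p$ into $\mathcal E_{p+1}$.

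Run Proposition 2.3(b), starting from the first coordinate vector. After $t$ steps, let $Q_t,Z_t$ be the products of the exact unitary matrices above. The stored pair is within $O(tN^2u)$ of $Q_t^*(A^{(0)},B^{(0)})Z_t$, where $(A^{(0)},B^{(0)})$ is the pair at the start of the search.

A solution $x$ created at step $t$ represents the fixed vector $Z_tx$. Right-hand sides are interpreted in the same way through $Q_t$. Moving stored coordinates forward by one step costs $O(N)$ and adds a relative error $O(N^2u)$. Since $t=O(\ell^2)$, we have implemented the basic operations for the fixed pair $(A^{(0)},B^{(0)})$, with
$$\eta=CN^2\ell^2u .$$

Only the current right-hand side needs to be updated at every step. At the end we also update the $O(\ell)$ vectors of the last two rounds, through $O(\ell)$ steps each. So the search costs $O(N^2\ell^2)$.

Each basic operation enlarges supports by at most one coordinate. Hence the search returns a nonzero $x\in\mathcal E_p$, with $p\le\min(N,C\ell^2)$, such that the final stored pair satisfies
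$$\|(A-\lambda B)x\|\le C\ell\eta\|x\|\quad\text{or}\quad\|(B-\lambda A)x\|\le C\ell\eta\|x\|,\qquad|\lambda|\le12 .$$

### Deflation

Put $y=Bx$ in the first case and $y=Ax$ in the second. Let $q=\min(p+1,N)$, so that $y\in\mathcal E_q$. Rotate the first $p$ columns and the first $q$ rows so that $x$ and $y$ move into $\mathcal E_1$. Below the diagonal, the first columns of both matrices now have norm $O(\ell\eta)$. Set these entries to zero.

Hessenberg–triangular form is violated only in the block with indices $2,\dots,q$. Make that block of $B$ triangular by row rotations. Then, for $i=q,q-1,\dots,4$ and $j=2,\dots,i-2$, do the following:

1. Annihilate $a_{ij}$ by rotating columns $j,j+1$.
2. Remove the resulting entry $b_{j+1,j}$ by rotating rows $j,j+1$.

These rotations involve only indices below $i$. They preserve the zeros already created and do not disturb rows below $q$. The form is thus restored in $O(q^2N)=O(\ell^2N^2)$ operations, with error $O(N^2u)$.

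Repeat on the trailing block. Apply all column rotations to the deflated rows as well, and accumulate $Q$ and $Z$. Each of the $N-1$ deflations costs $O(N^2\ell^2)$ and adds an error $O(N^2\ell^3u)$. The transformations are unitary, so the errors add. This proves Theorem 1. ∎

## 4. A product linearization

We start from a tropically scaled companion pencil $A_w-\lambda B_wD_w$, as in [20]:
$$A_w=\begin{bmatrix}0&I&&\\&\ddots&\ddots&\\&&0&I\\-\frac{P_0}{w_0}&-\frac{P_1}{w_1}&\cdots&-\frac{P_{d-1}}{w_{d-1}}\end{bmatrix},\qquad
\begin{aligned}B_w&=\operatorname{diag}(I,\dots,I,P_d/w_d),\\ D_w&=\operatorname{diag}(\tau_1^{-1}I,\dots,\tau_d^{-1}I).\end{aligned}$$
Let $\xi(\lambda)=[w_0I,\ w_1\lambda I,\ \dots,\ w_{d-1}\lambda^{d-1}I]^T$. The first $d-1$ block rows annihilate $\xi$, and the last maps it to $-P$.

We use the following case of the theorem on strong block minimal bases pencils ([11]; see also [7, §3]). If the last block row is replaced by any pencil $h(\lambda)$, the result is a strong linearization of $-h(\lambda)\xi(\lambda)$, regarded as having grade $d$. Indeed, up to scaling and permutation it is a block Kronecker pencil.

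The next lemma is a quantitative form of the argument in [21, 20].

**Lemma 4.1.** *If $\|E\|_F,\|F\|_F\le\delta$ and $d^2\delta$ is small, then $A_w+E-\lambda(B_w+F)D_w$ is a strong linearization of some $P+\Delta P$ with $\|\Delta P_i\|_F\le Cd^{3/2}\delta\,w_i$.*

*Proof.* The case $d=1$ is immediate. Let $K_0=[0\ I]$, $K_1=[I\ 0]$, $E_1$ and $F_1$ be the first $d-1$ block rows of $A_w$, $B_w$, $E$ and $F$. We seek $X$, $W$ and $W'=D_wWD_w^{-1}$, all of small norm, with
$$(I+X)(K_0+E_1)(I+W)=K_0,\qquad(I+X)(K_1+F_1)(I+W')=K_1.\tag{7}$$

First consider the linear system $XK_0+K_0W=G$, $XK_1+K_1W'=H$. In blocks, with $X_{a0}=X_{ad}=0$, it reads
$$X_{a,b-1}+W_{a+1,b}=G_{ab},\qquad X_{ab}+W'_{ab}=H_{ab}\qquad(1\le a<d,\ 1\le b\le d),$$
where $W'_{ab}=(\tau_b/\tau_a)W_{ab}$. It splits into one recurrence for each block diagonal of the unknowns.

- Below the main diagonal, start from $W_{a+1,1}=G_{a1}$ and move down. Here $\|W'_{ab}\|_F\le\|W_{ab}\|_F$.
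- On and above the main diagonal, start from $W'_{dd}=0$ or $W'_{ad}=H_{ad}$ and move up. Here $\|W_{ab}\|_F\le\|W'_{ab}\|_F$.

In both cases every multiplier has modulus at most one. So each unknown block is bounded by the sum of the at most $2d$ right-hand sides in its recurrence. The linear map $(G,H)\mapsto(X,W,W')$ therefore has norm $O(d)$, with Frobenius norms on both sides.

Now move the remaining terms of (7) to the right-hand side. On a ball of radius $R\le1$, the resulting fixed-point map has values of norm at most $Cd(\delta+R^2)$. Since $d^2\delta$ is small, it maps a ball of radius $O(d\delta)$ into itself. Brouwer's theorem gives a solution of (7) in that ball.

Multiply the perturbed pencil by $\operatorname{diag}(I+X,I)$ on the left and by $I+W$ on the right. By (7), its first $d-1$ block rows are restored. The last block rows of $A_w$ and $B_w$ have norm at most $\sqrt d$, so they change by $O(d^{3/2}\delta)$. Finally, the blocks of both $\xi$ and $\lambda D_w\xi$ have the form $w_i\lambda^iI$. The cited theorem gives the claim. ∎

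### The factors

From the exponents of the computed norms $\|P_i\|_F$ and their upper convex hull, compute powers of two $\hat w_i\in[w_i,8w_i]$. The pencil built from $\hat w$ differs from the one above by left and right diagonal scalings with entries in $[\frac18,8]$. Its diagonal factor differs from $D_w$ by such a scaling too. So Lemma 4.1 holds for it with different constants.

Apply this construction to $P^T$ and transpose the result. Rescale $\lambda$ by a power of two, which affects neither $\kappa$ nor (1). We obtain, without rounding error, a linearization
$$A-\lambda DB,\qquad D=\operatorname{diag}(2^{-\nu_1},\dots,2^{-\nu_N}),$$
with integers $0\le\nu_i\le m$ and $1\le m\le\log_2\kappa+6$. Here $\|A\|\le C\sqrt d$ and $\|B\|\le1$.

For $1\le j\le m$, let $T_j$ be diagonal with
$$(T_j)_{ii}=\tfrac12\ \text{ if }\nu_i<j,\qquad (T_j)_{ii}=1\ \text{ otherwise}.$$
Then $T_m\cdots T_1=2^{-m}D^{-1}$. So the linearization is strictly equivalent to
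$$T_m\cdots T_1A-2^{-m}\lambda B.\tag{8}$$

**Theorem 4.2.** *Perturb each of $A,B,T_1,\dots,T_m$ by an arbitrary dense matrix of Frobenius norm at most $\delta$, where $d^3m\delta$ is small. Then the perturbed pencil (8) is a strong linearization of some $P+\Delta P$ with $\|\Delta P_i\|_F\le Cd^2m\delta\,w_i$.*

*Proof.* Order the coordinates so that $\nu_i$ is nondecreasing. Then the diagonals of $T_j$ and of $\Phi_j=T_j\cdots T_1$ are nondecreasing. Write the perturbed factors as $T_j(I+E_j)$, with $\|E_j\|_F\le2\delta$.

We claim that the perturbed partial product equals $U_j\Phi_jL_j$, where $U_j$ is upper triangular, $L_j$ is lower triangular, and both are within $O(j\delta)$ of $I$ in the Frobenius norm.

Assume this for $j-1$, and factor
$$I+U_{j-1}^{-1}E_jU_{j-1}=UL$$
with $U$ upper and $L$ lower triangular, both within $O(\delta)$ of $I$. Such factors exist by the contraction mapping theorem, because taking a triangular part does not increase the Frobenius norm. The next partial product is then $U_j\Phi_jL_j$, with
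$$U_j=T_j(U_{j-1}U)T_j^{-1},\qquad L_j=(\Phi_{j-1}^{-1}L\Phi_{j-1})L_{j-1}.$$
By monotonicity of the diagonals, neither conjugation increases the modulus of any entry. So the distances from $I$ grow by $O(\delta)$, which proves the claim.

The perturbed pencil is therefore strictly equivalent to
$$L_m(A+\Delta A)-\lambda D\,U_m^{-1}(B+\Delta B).$$
This changes $A$ and $B$ by $O(\sqrt d\,m\delta)$ and leaves $D$ exact. Apply Lemma 4.1. ∎

A *periodic Schur form* of (8) consists of unitary matrices $Z,Q_0,\dots,Q_m$ for which $Q_0^*AZ$, $Q_j^*T_jQ_{j-1}$ and $Q_m^*BZ$ are all upper triangular [5]. The pairs $(\alpha_j,\beta_j)$ are then products of diagonal entries. The rounding errors in these products can be assigned to the diagonal of the first factor. By Theorem 4.2, any normwise backward stable computation of this form gives (1).

The next result shows why a product is needed.

**Proposition 4.3.** *Let a regular formal product $F_1^{\pm1}\cdots F_r^{\pm1}$, of any size, represent $p(\lambda)=(\lambda-1)(\lambda-t)$, where $t\ge2$. Suppose that whenever each $F_j$ is perturbed by at most $\delta\|F_j\|$, the finite eigenvalues are the roots of some $p+\Delta p$ with $|\Delta p_i|\le\varepsilon w_i$. Then $\varepsilon\ge\min(1,\delta t^{1/r})/C$.*

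*Proof.* Take a periodic Schur form, and consider the two diagonal positions that carry the eigenvalues $1$ and $t$. In some factor $F_j$, the moduli of these two entries differ by a factor of at least $t^{1/r}$. The smaller one is at most $t^{-1/r}\|F_j\|$. So an allowed perturbation multiplies it by $1+\delta t^{1/r}$. This multiplies or divides the product of the two roots by that number. But the product of the roots is the ratio of the extreme coefficients, and for $\varepsilon\le\frac12$ it changes by a relative amount $O(\varepsilon)$. ∎

Here $\kappa$ is comparable to $t$. The case $r=2$ shows that every linearization of $p$, Fiedler-like or not, amplifies some small normwise errors by a factor of order $\sqrt\kappa$. Amplification $O(\log\kappa)$ requires at least of order $\log\kappa/\log\log\kappa$ factors.

## 5. Proof of Theorem 2

By Theorem 4.2, it suffices to compute a periodic Schur form of (8) with error $(N\Lambda)^{O(1)}u$ in each factor. Scale $A$ and $B$ by a common power of two, of order $N^{-1/2}$, so that their Frobenius norms are at most one. Below, $\eta,\gamma,\theta,\gamma'$ are quantities of the form $(N\Lambda)^{O(1)}u$, fixed in that order.

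We deflate one eigenvalue at a time. From now on $A,B,T_j$ denote the current trailing blocks, which are dense. Put
$$\Phi_j=T_j\cdots T_1,\qquad\Psi_j=(2T_{j+1})^{-1}\cdots(2T_m)^{-1},\qquad\Phi_0=\Psi_m=I .$$
As long as $m$ times the accumulated error is small, two properties hold.

- **(P1)** Every product of consecutive $T_i$, or of consecutive $(2T_i)^{-1}$, has norm at most $2$.
- **(P2)** $\sigma_{\min}[\Phi_j\ \ \Psi_j]\ge\frac12$ for every $j$.

To see this, note that initially all $T_i$ and $(2T_i)^{-1}$ are contractions. The $i$th diagonal entries of $\Phi_j$ and $\Psi_j$ are $2^{-\max(j-\nu_i,0)}$ and $2^{-\max(\nu_i-j,0)}$, and one of them equals one. Errors of size $\delta$ change these products by $O(m\delta)$. The bounds then survive unitary changes of basis and passage to the trailing blocks of block upper triangular matrices.

**What one deflation needs.** We will find a unit vector $x$ and nonzero vectors $q_0,\dots,q_m$ with
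$$\operatorname{dist}(Ax,\mathbb Cq_0)\le C\gamma',\quad \operatorname{dist}(Bx,\mathbb Cq_m)\le C\gamma',\quad\|q_j-T_jq_{j-1}\|\le C\gamma'\|q_j\|.\tag{9}$$
Rotate each of these vectors to the first coordinate of its space. The first column of every factor is then $O(\gamma')$ below the diagonal, and we set those entries to zero. At most $N$ such steps give the periodic Schur form.

### Step 1: an approximate eigenvector at its own scale

Let $M(\lambda)=A-\lambda\Psi_0B$. Since $\Phi_j\Psi_0=2^{-j}\Psi_j$, the pencil *at scale $j$* is
$$M_j(\mu):=\Phi_jM(2^j\mu)=\Phi_jA-\mu\Psi_jB .$$
Form all $\Phi_j$, $\Psi_j$ and $M_j$, and reduce a copy of each $M_j$ to Hessenberg–triangular form. This costs $O(mN^3)$. By (P1), it provides the basic operations for every $M_j$, with accuracy $\eta$ and at cost $O(N^2)$ each.

Fix a unit vector $b$ and run the following chains.

- (a) For $M_0$, run $(b,0,2)$.
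- (b) For each $M_j$, run $(\Phi_jb,s,\rho)$ with $\rho=2^{-6}$, for all $s\in\frac\rho4(\mathbb Z+i\mathbb Z)$ with $\frac14\le|s|\le4$.
- (c) For the reversal of $M_m$, run $(\Phi_mb,0,2)$.

We claim that this leads to a unit vector $x$ satisfying one of the following.

- (I) $\|(A-\mu\Psi_0B)x\|\le\gamma$, with $|\mu|\le C$.
- (II) $\|M_h(\mu)x\|\le\gamma$ for some $h$, with $1/C\le|\mu|\le C$.
- (III) $\|(B-\mu\Phi_mA)x\|\le\gamma$, with $|\mu|\le C$.

If a chain of type (a), (b) or (c) is fast, Proposition 2.3(a) gives (I), (II) or (III), respectively. For (II) we use $6\rho<\frac18$.

Suppose all chains are slow. Turn the patch from (c) into an outer patch for $M_m$ by (4), and regard every patch as a function of $\lambda$. The cores of the three types cover $|\lambda|\le\frac12$, $\frac12\le|\lambda|\le2^{m+1}$ and $|\lambda|\ge2^{m+1}$, respectively. Lemma 2.2 applies with $p=O(m)$. The first solve in (a) shows that $Y\ge1/C$, so the errors in the computed vectors $\Phi_jb$ are $O(\eta Y)$.

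The lemma returns two regions that meet. At least one is of type (b), and their scales differ by $O(1)$. Let $h$ be the larger scale. Then $\mu=2^{-h}\lambda$ has modulus between $1/C$ and $C$. By (P1), both patches satisfy
$$\|\Phi_h(M(\lambda)y-b)\|\le Ck\eta Y .$$
Subtracting and normalizing gives (II), with $\gamma=Cmk\eta$.

### Step 2: the vectors $q_j$

In case (I), set $q_m=Bx$ and compute $q_{j-1}=T_j^{-1}q_j$. In case (III), set $q_0=Ax$ and compute $q_j=T_jq_{j-1}$. If the starting vector is zero, use any nonzero vector instead. By (P1), these sequences satisfy (9).

In case (II), put $\pi_{ij}=\min(1,2^{i-j})$ and $\phi_j=\pi_{hj}$. Start from
$$q_j=\Phi_jAx\quad(j\le h),\qquad q_j=\phi_j\,\mu\Psi_jBx\quad(j>h).$$
Then $\|q_j\|\le C\phi_j$, and the *defects* $e_j=q_j-T_jq_{j-1}$ satisfy $\|e_j\|\le\theta\phi_j$, where $\theta=C\gamma\geq2\eta$. Also
$$\|q_0-Ax\|\le\theta,\qquad\|q_m-\phi_m\mu Bx\|\le\theta\phi_m.\tag{10}$$
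This is not yet (9), because $\|q_j\|$ may be far smaller than $\phi_j$. We repair the sequence by iterative refinement.

Call a sequence $\omega\ge0$ *admissible* if $\omega_{j-1}/2\le\omega_j\le\omega_{j-1}$ for all $j$. Equivalently, $\pi_{ij}\omega_i\le\omega_j$ for all $i,j$. The sequence $\phi$ is admissible, and so is the maximum of two admissible sequences. The least admissible majorant of $\|q_j\|$ is
$$\hat q_j=\max_i\pi_{ij}\|q_i\| .$$

**A sweep.** Compute all defects. For each $i$, use (P2) and a QR factorization to solve
$$\Phi_if+\Psi_ig=e_i,\qquad\|f\|,\|g\|\le C\|e_i\| .$$
Add $\Phi_jf$ to $q_j$ for $j<i$, and add $-\pi_{ij}\Psi_jg$ to $q_j$ for $j\ge i$. Since $T_j\Psi_{j-1}=\Psi_j/2$, this correction has defect $-e_i$ at $i$ and zero elsewhere. Its $j$th term has norm at most $C\pi_{ij}\|e_i\|$.

Suppose that $\omega$ is admissible, $\|q_j\|\le\omega_j$ and $\|e_j\|\le\theta\omega_j$. Then a sweep changes $q_j$ by at most $Cm\theta\omega_j$. In exact arithmetic it removes all defects. Every rounding error that affects index $j$ is at most $(Nm)^{O(1)}u$ times a quantity that is $O(\omega_j)$. So the new defects are at most $\eta\omega_j$, if $\eta$ was chosen large enough. The sweep does not need to know $\omega$.

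**Iteration.** Let $q^{(t)}$ be the sequence after $t$ sweeps, and put
$$\omega^{(t)}=\max\big(\hat q^{(t)},\,2^{-t}\phi\big).$$
We claim that the defects of $q^{(t)}$ are at most $\theta\omega^{(t)}$. This holds for $t=0$. If it holds for $t$, the next sweep changes $q$, and hence $\hat q$, by at most $Cm\theta\omega^{(t)}$. Therefore
$$\tfrac12\omega^{(t)}\le\omega^{(t+1)}\le(1+Cm\theta)\,\omega^{(t)} .$$
The new defects are at most $\eta\omega^{(t)}\le\theta\omega^{(t+1)}$, which proves the claim.

Perform $t=m+\ell$ sweeps. The weights remain $O(\phi)$ throughout. So (10) still holds with $\theta$ replaced by $\gamma'=Cm(m+\ell)\theta$. As $|\mu|\ge1/C$, the first two bounds in (9) follow. For the third, there are two cases.

*Case 1: $\hat q_j<2^{-t}\phi_j$ for some $j$.* The ratio $\hat q_i/\phi_i$ changes by at most a factor two from one index to the next. Hence $\hat q_i\le u\phi_i$ for all $i$. By (10), both $\|Ax\|$ and $\|Bx\|$ are $O(\gamma')$. Then any nonzero sequence computed by $q_j=T_jq_{j-1}$ satisfies (9). The algorithm tests these two norms first, and uses such a sequence when both are this small.

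*Case 2: $\omega^{(t)}=\hat q>0$.* Run the recurrence $q_i=T_iq_{i-1}+e_i$ forward and backward from index $j$. By (P1) and admissibility,
$$\pi_{ij}\|q_i\|\le2\|q_j\|+Cm\theta\,\hat q_j\quad\text{for all }i .$$
Maximizing over $i$ gives $\hat q_j\le4\|q_j\|$. So $q_j\neq0$ and $\|e_j\|\le4\theta\|q_j\|$, which completes (9).

### Cost and error

One deflation uses $O(mN^3)$ operations for products and factorizations, $O((m+\ell)\ell N^2)$ for chains, $O(m^2\ell^2N)$ for Lemma 2.2, and $O((m+\ell)m^2N^2)$ for sweeps. All deflations together cost $O(N^4\Lambda+N^3\Lambda^4)$.

The accumulated error in each factor is $O(N\gamma')$. Under the hypothesis of the theorem, this is small enough for (P1) and (P2) to hold throughout, and for Theorem 4.2 to apply after the scaling is undone. That theorem gives (1). ∎
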